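\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\bp}{\mathbf p}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Cylindrical singularities in the Heisenberg group]{Regularity and cylindrical singularities of mean-convex horizontal mean curvature flow in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every singularity of a mean-convex horizontal mean curvature flow in the first Heisenberg group, with locally Lipschitz arrival time, is modelled on the round vertical cylinder. No symmetry, convexity or smoothness is assumed. This establishes the conjecture of Bombardieri, Fogagnolo and Franceschi on the shape at extinction for all the flows they construct, and for flows issuing from smooth uniformly convex bodies. The proof rests on a regularity theory for the arrival time: it is of class $C^1$, its horizontal gradient is Lipschitz for the sub-Riemannian distance, and it is smooth off the characteristic set. We also obtain the exact blow-up rate of the curvature at characteristic points, and exclude compact self-similar solutions in this class.
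\end{abstract}

\maketitle

\section{Introduction}

We work in the first Heisenberg group $\bH$. This is $\R^3$, with points $p=(\xi,z)$, $\xi=(x,y)$, and with the product and dilations
\[
(\xi,z)*(\xi',z')=\big(\xi+\xi',z+z'+\tfrac12\xi\wedge\xi'\big),\qquad \delta_r(\xi,z)=(r\xi,r^2z).
\]
The left-invariant fields $X=\partial_x-\frac y2\partial_z$ and $Y=\partial_y+\frac x2\partial_z$ define the sub-Riemannian distance $d$, the horizontal gradient $\nabla$, the symmetrized horizontal Hessian $\nabla^2$ and its trace $\Delta$. We set $Z=[X,Y]=\partial_z$.

A mean-convex horizontal mean curvature flow is described by its \emph{arrival time} $u$, a viscosity solution of
\begin{equation}\label{MCF}\tag{MCF}
-\Delta u+\frac{\nabla^2u(\nabla u,\nabla u)}{|\nabla u|^2}=1\qquad\text{in }\Omega .
\end{equation}
The moving surfaces are $\Gamma_t=\{u=t\}$, and the flow starts from $\partial\Omega$ if $u=0$ there. Their horizontal mean curvature is $H=1/|\nabla u|$. The law of motion loses its classical meaning on the \emph{characteristic set} $\cC=\{\nabla u=0\}$.

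In Euclidean space the singularities of mean-convex flows are well understood. Convex hypersurfaces shrink to round points \cite{Hui,GH}, all singularities are spherical or cylindrical \cite{Wh00,Wh03}, and the arrival time is twice differentiable \cite{CM}. In $\bH$, weak solutions have been studied in \cite{CC,DDR,FLM,BC,CNP}, but their fine structure has remained unknown. The smoothness results of \cite{CCM15} concern graphs over the group, which have no characteristic points. For compact surfaces, the extinction profile was computed for the explicit evolution of the Kor\'anyi sphere found in \cite{FLM}.

Bombardieri, Fogagnolo and Franceschi \cite{BFF} recently constructed solutions of \eqref{MCF} for two classes of domains, and excluded self-similar evolutions in the axisymmetric class. They conjectured that, in a suitable class of compact mean-convex flows that become extinct at a point, no compact self-similar profile appears and the asymptotic shape is a vertical cylinder. Our main result proves this at every singular point of every flow whose arrival time is locally Lipschitz. Unless $d$ is mentioned, ``Lipschitz'' and ``$C^1$'' have their Euclidean meaning. Set
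\[
u_{p,r}(q)=r^{-2}\big(u(p*\delta_rq)-u(p)\big).
\]

\begin{thm}\label{thm:cyl}
Let $\Omega\subset\bH$ be open and let $u$ be a locally Lipschitz viscosity solution of \eqref{MCF}. Then $u\in C^1(\Omega)$. If $p$ is a singular point, meaning that $du(p)=0$, then
\[
u_{p,r}\longrightarrow-\frac{x^2+y^2}{2}\qquad\text{as }r\to0,
\]
locally uniformly in $\bH$ and smoothly off the $z$-axis. In particular, with $T=u(p)$,
\[
\delta_{1/\sqrt{T-t}}\big(p^{-1}*\Gamma_t\big)\longrightarrow\{x^2+y^2=2\}\qquad\text{as }t\uparrow T,
\]
locally smoothly and with multiplicity one.
\end{thm}

Extinction points are maximum points of $u$, so they are covered. Our second result describes the rest of the flow. We write $\nabla^nu$ for the collection of all derivatives of order $n$ along $X$ and $Y$.

\begin{thm}\label{thm:reg}
Let $u$ be as in Theorem~\ref{thm:cyl}.
\begin{enumerate}
\item[(i)] $\nabla u$ is locally Lipschitz with respect to $d$, and $\cC$ has measure zero.
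\item[(ii)] $u\in C^\infty(\Omega\setminus\cC)$, and $|\nabla^nu|\le C(n,K,u)|\nabla u|^{2-n}$ on $K\setminus\cC$ for all $n\ge2$ and all compact $K\subset\Omega$.
\item[(iii)] Away from the singular points, $\Gamma_t$ is a $C^1$ surface with isolated characteristic points. If $p$ is one of these, there are $c,C>0$ such that $c\le H(q)\,d(p,q)\le C$ for all $q\in\Gamma_t\setminus\{p\}$ near $p$.
\end{enumerate}
\end{thm}

Curvature blow-up at characteristic points was discovered in \cite[Theorem~5.5]{BFF}, along a sequence and assuming that the level sets form a generalized $C^2$-foliation. Item (iii) gives its exact rate, with no assumption on the level sets.

The Lipschitz hypothesis holds for the known solutions. Let $\Omega$ be bounded with $C^2$ boundary, and consider the following conditions. The first two are those of \cite[Theorem~1.1]{BFF}.
\begin{itemize}
\item[(A)] $\partial\Omega$ is an axisymmetric topological sphere on which $H$ has a positive continuous extension.
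\item[(B)] $\partial\Omega$ has no characteristic points and $H>0$ on it.
\item[(C)] $\partial\Omega$ is smooth, and its Euclidean second fundamental form is positive on all nonzero horizontal tangent vectors.
\end{itemize}
The Pansu sphere satisfies (A), and smooth uniformly convex bodies satisfy (C).

\begin{thm}\label{thm:lip}
Under {\rm(A)} or {\rm(B)}, the solutions constructed in \cite[Theorem~1.1]{BFF} are locally Lipschitz in $\Omega$. Under {\rm(C)}, \eqref{MCF} has a Lipschitz solution vanishing on $\partial\Omega$. All these flows are therefore asymptotically cylindrical at each extinction point.
\end{thm}

We also extend \cite[Theorem~1.4]{BFF} to arbitrary shapes.

\begin{cor}\label{cor:ss}
Let $\Omega$ be bounded, and let $u\in C(\overline\Omega)$ be a locally Lipschitz solution of \eqref{MCF} vanishing on $\partial\Omega$, with $T=\max u$. Then there is no positive function $\lambda$, with $\lambda(t)\to0$ as $t\uparrow T$, such that $\Gamma_t=\delta_{\lambda(t)}(\partial\Omega)$ for $0\le t<T$.
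\end{cor}

Mean convexity cannot be dropped. The polynomial $|\xi|^4+12t|\xi|^2+16z^2+12t^2$ of \cite{FLM} solves the level-set equation also for $t<0$, and its zero sets are then the dilates of the embedded torus $\{(|\xi|^2-6)^2+16z^2=24\}$. We do not show that convex bodies shrink to a single point, and we do not treat solutions that fail to be locally Lipschitz.

No analogue of Huisken's monotonicity formula is used. Its place is taken by the bound on $Zu$, which is invariant under the rescaling $u\mapsto u_{p,r}$. The proof has three parts.

The first is a noncollapsing estimate, which plays the role of those in \cite{Wh00,SW,And}. It implies that the flow is flat wherever $u$ oscillates much more than quadratically. The argument uses explicit barriers and is inspired by Wang's study of the width of convex solutions \cite{Wang}. It starts from the quasiconcavity of $u$ along horizontal lines; see \cite{KLZZ} for related criteria.

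The second part shows that flat flows are smooth. For minimal surfaces in $\bH$ one only has regularity along the horizontal leaves \cite{CCM09}. Here the speed is positive, so the linearized equation is of Kolmogorov type and is hypoelliptic. Similar mechanisms appear in \cite{CPP,CLM}, and we exploit ours by the perturbation method of \cite{Caf,Sav}.

The third part proves that $Zu$ is continuous across $\cC$. By doubling the variables \cite{CIL}, we show that in a blow-up the largest and smallest values of $Zu$ are attained at non-characteristic points. The strong maximum principle then forces them to coincide. At a singular point the blow-up is thus independent of $z$, and it is identified by the classification of ancient convex curves \cite{DHS}.

\subsection{Structure of the paper}
Section~\ref{s:pre} fixes the notation and constructs the barriers. The three parts above occupy Sections~\ref{s:nc}, \ref{s:flat} and~\ref{s:char}. Theorems~\ref{thm:cyl} and~\ref{thm:reg} and Corollary~\ref{cor:ss} are proved at the end of Section~\ref{s:char}, and Theorem~\ref{thm:lip} in Section~\ref{s:lip}.

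\section{The Heisenberg group and the arrival time equation}\label{s:pre}

\subsection{Notation}
Horizontal vectors are identified with elements of $\R^2$, and $\xi\in\R^2$ with $(\xi,0)\in\bH$. We set $J(x,y)=(-y,x)$. Horizontal lines are the curves $s\mapsto p*sa$ with $a\in\R^2\setminus\{0\}$, and $\nabla^2\Phi(a,a)$ is the second derivative of $\Phi$ along them. Closed $d$-balls are denoted by $B_r(p)$, and $B_r=B_r(0)$. Rotations are always about the $z$-axis. We also use the coordinates $[x,y,w]$ with $w=z-xy/2$, in which
\[
X=\partial_x-y\partial_w,\qquad Y=\partial_y,\qquad Z=\partial_w.
\]

The \emph{upper limit} of a sequence of functions $f_j$ is
\[
f(p)=\sup\{\limsup_j f_j(p_j):p_j\to p\}\in[-\infty,\infty].
\]
By compactness of $\Gamma$-convergence, we may always pass to a subsequence for which every $p$ has \emph{recovery points} $p_j\to p$ with $f_j(p_j)\to f(p)$.

\subsection{Viscosity solutions}
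We use the notion of \cite[Definition~2.8]{BFF}.

\begin{defn}
A continuous function $u$ is a viscosity solution of \eqref{MCF} if, whenever $\Phi\in C^2$ touches $u$ from below (from above), at the contact point
\[
\tr\big((I-\eta\otimes\eta)\nabla^2\Phi\big)\le-1\qquad(\text{respectively }\ge-1).
\]
Here $\eta=\nabla\Phi/|\nabla\Phi|$ if $\nabla\Phi\ne0$, and otherwise $\eta$ is some vector with $|\eta|\le1$. For $M\ge1$, an \emph{$M$-solution} is a locally Lipschitz viscosity solution with $|Zu|\le M$ almost everywhere.
\end{defn}

If $\nabla\Phi\neq0$, the trace equals $\nabla^2\Phi(\tau,\tau)$, where $\tau$ is a unit vector orthogonal to $\nabla\Phi$. This quantity is multiplied by $F'(\Phi)$ when $\Phi$ is replaced by $F(\Phi)$, with $F'>0$. Viscosity solutions are stable under locally uniform convergence. The class of $M$-solutions is invariant under $u\mapsto u_{p,r}$, under rotations, and under the reflection $(x,y,z)\mapsto(x,-y,-z)$.

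\subsection{The linearized operator}
Where a solution $u$ is smooth and $\nabla u\ne0$, write
\[
g=|\nabla u|,\qquad m=Zu,\qquad \nu=-\nabla u/g=(\cos\theta,\sin\theta),\qquad\tau=J\nu .
\]
The equation says that $\tau\theta=H=1/g$. Since $2\nabla^2u(\tau,\nu)=m-2\tau g$, its linearization is
\begin{equation}\label{eq:L}
Lf=\nabla^2f(\tau,\tau)+B\,\tau f=\tau(\tau f)+H\,\nu f+B\,\tau f,\qquad B=\frac{m-2\tau g}{g}.
\end{equation}
The right-invariant fields $\tilde X=X+yZ$, $\tilde Y=Y-xZ$ and $Z$ commute with $X$ and $Y$. Hence $L$ annihilates $\tilde Xu$, $\tilde Yu$ and $m$, which gives $L(g\nu)=(mB+2\tau m)\nu$. On the other hand, $L(g\nu)=(Lg-gH^2)\nu+(gL\theta+2H\tau g)\tau$. Therefore
\begin{equation}\label{eq:Lg}
Lm=0,\qquad gLg=1+m^2+2(g\,\tau m-m\,\tau g),\qquad L\theta+2(\tau\log g)\,\tau\theta=0.
\end{equation}

\subsection{Barriers}
The first barrier is a grim reaper in the variable $\log y$.

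\begin{lem}\label{lem:strip}
There are $k>1$ and $c,C>0$, depending only on $M$, with the following property. Let $\eta,R>0$ and let $u$ be an $M$-solution near $\{|x|\le R,\ \eta/k\le y\le k\eta,\ |w|\le C\eta^2\}$. Then
\[
u[0,\eta,0]\ge\min\big\{u[\pm R,y,0]:\eta/k\le y\le k\eta\big\}+c\eta R-C\eta^2 .
\]
\end{lem}

\begin{proof}
By scaling, take $\eta=1$. Let $M'=M+1$ and $k=e^{\pi M'}$. For $1/k<y<k$ set
\[
q(y)=-M'\tan\frac{\log y}{2M'},\qquad\Psi(y)=\int_1^ysq(s)\,ds .
\]
Then $yq'=-\frac12(1+q^2/M'^2)$, $\Psi\le0$, and $\Psi\to-\infty$ at both endpoints. For a small $\sigma=\sigma(M)\le1/k$ let
\[
\Phi=\Psi(y)-\sigma\sqrt{1+x^2}-\sigma w^2,
\]
and minimize $u-\Phi$ over $|x|\le R$, $1/k<y<k$, $|w|\le M/\sigma$. Since $|Zu|\le M$, at a minimum point we have $|w|<M/\sigma$ and $|\Phi_w|\le M$.

Suppose that $|x|<R$ there. We have $X\Phi=\Phi_x-y\Phi_w$, so $|X\Phi|\le M'y$, and $Y\Phi=yq$. If $\nabla\Phi\ne0$, the relation $\tau_1X\Phi+\tau_2yq=0$ gives $q^2\tau_2^2\le M'^2\tau_1^2$ and
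\begin{align*}
\nabla^2\Phi(\tau,\tau)&=(\Phi_{xx}+y^2\Phi_{ww})\tau_1^2-\Phi_w\tau_1\tau_2+\Psi''\tau_2^2\\
&=(\Phi_{xx}+y^2\Phi_{ww})\tau_1^2-y^{-1}\Phi_x\tau_1\tau_2+yq'\tau_2^2\ \ge\ -4\sigma k^2-\tfrac12 .
\end{align*}
If $\nabla\Phi=0$, then $y=1$, $|\Phi_w|\le\sigma$ and $\nabla^2\Phi=\operatorname{diag}(0,-\frac12)+O(\sigma)$. For small $\sigma$, both cases contradict the definition of solution.

Hence $|x|=R$ at the minimum point. The claim follows, since $\sigma w^2-M|w|\ge-M^2/(4\sigma)$.
\end{proof}

\begin{cor}\label{cor:qc}
An $M$-solution is quasiconcave on every horizontal segment contained in its domain. Consequently, if $\xi\in[\xi_0,\xi_1]$ and $u$ is defined on a large enough ball about $p$, then
\begin{equation}\label{eq:Q}
u(p*\xi)\ge\min\{u(p*\xi_0),u(p*\xi_1)\}-M|\xi_0\wedge\xi_1| .
\end{equation}
\end{cor}

\begin{proof}
Letting $\eta\to0$ in Lemma~\ref{lem:strip} gives quasiconcavity at midpoints, which suffices by continuity. For \eqref{eq:Q}, use the horizontal segment through $p*\xi$ with endpoints $p*(\xi_i,\frac12\xi\wedge\xi_i)$.
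\end{proof}

The second barrier says that long flat sides move slowly.

\begin{lem}\label{lem:box}
Let $u$ be a solution near the box $\{|x|\le R,\ 0\le y\le\ell,\ |w|\le R\ell\}$. Suppose that $u\ge t_0$ on the box and $u\ge t_1$ on its face $y=0$. Then
\[
u[0,y,0]\ge\min\Big\{t_1,\ t_0+\frac{R^2}{13}\Big(1-\frac y\ell\Big)\Big\}\qquad\text{for }0\le y\le\ell .
\]
\end{lem}

\begin{proof}
Let $\Phi=t_0+\frac{R^2}{13}\big(1-\frac y\ell-\frac{x^2}{R^2}-\frac{w^2}{R^2\ell^2}\big)$. In the box, $Y\Phi\ne0$ and $|\tau_2|\le4\ell/R$, while $XX\Phi\ge-4/13$ and $|\Phi_w|\le 2R/(13\ell)$. So $\nabla^2\Phi(\tau,\tau)\ge-12/13$. Let $F$ be smooth with $0<F'\le1$ and $F(s)\le\min\{s,t_1\}$. Then $u-F(\Phi)$ is nonnegative on the boundary of the box and has no interior minimum. Now let $F(s)\to\min\{s,t_1\}$.
\end{proof}

The third is a strong maximum principle for vertical planes.

\begin{lem}\label{lem:line}
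Let $u_j$ be $M$-solutions on balls exhausting $\bH$, with $u_j(0)=0$, and let $U$ be the upper limit of $\min\{u_j,0\}$. If $U(x,y,0)\le-1$ whenever $y<0$, then $U=0$ on the $x$-axis.
\end{lem}

\begin{proof}
The function $U$ is also the upper limit of $F_j(u_j)$, for suitable smooth $F_j$ with $0<F_j'\le1$. By the usual stability argument, $\nabla^2\Phi(\tau,\tau)\ge-1$ at every finite local maximum of $U-\Phi$ where $\nabla\Phi\ne0$.

Fix $R>0$, then a small $\sigma>0$, then a large $N$. Maximize $U-\Phi$, where
\[
\Phi=-\sigma x+\frac{\sigma^2}4\log(1+Ny)+z^2,
\]
over $|x|\le R$, $-\frac1{2N}\le y\le1$, $|z|\le\frac1{2M}$. At a maximum point, $0\ge U\ge\Phi>-\frac12$. The hypothesis and $|Zu_j|\le M$ give $y\ge0$. It follows that
\[
x\ge0,\qquad z^2\le\sigma R,\qquad Ny\le C(\sigma,R),\qquad U\ge-\sigma R .
\]
If $x<R$, the point is interior. As $N\to\infty$ we have $X\Phi\to-\sigma$ and $Y\Phi\sim\frac{\sigma^2N}{4(1+Ny)}\to\infty$. Hence
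\[
\nabla^2\Phi(\tau,\tau)=-\frac{\sigma^2N^2\tau_2^2}{4(1+Ny)^2}+\frac12(x\tau_2-y\tau_1)^2\longrightarrow-4,
\]
which is impossible. Thus $x=R$ for large $N$. Letting $N\to\infty$ and then $\sigma\to0$, upper semicontinuity gives $U(R,0,0)=0$. The point $(-R,0,0)$ is treated in the same way.
\end{proof}

\section{Noncollapsing and flatness}\label{s:nc}

Theorems~\ref{thm:cyl} and~\ref{thm:reg} are local. Until Section~\ref{s:lip} we may therefore fix a solution $u$ with $|\nabla u|,|Zu|\le M$ almost everywhere in $\Omega$. The letter $K$ denotes an arbitrary compact subset of $\Omega$. Constants may depend on $u$ and $K$ unless stated otherwise.

\subsection{Noncollapsing}
For $p\in K$ and small $r$, define the width
\[
W(p,r)=\min_{|e|=1}\ \max\big\{|\langle\xi,e\rangle|:\ \xi\in\R^2,\ |\xi|\le1,\ u_{p,r}(\xi)\ge-1\big\}.
\]

\begin{prop}\label{prop:nc}
There are $c_0,r_0>0$ such that $W(p,r)\ge c_0$ for all $p\in K$ and $r\le r_0$.
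\end{prop}

\begin{proof}
We claim that there are $\eps_1,r_0>0$ such that $W(p,2r)\le W(p,r)$ whenever $r\le r_0$ and $W(p,r)\le\eps_1$. Since $W(p,r)\ge\min\{1,r/M\}$, the proposition then follows by doubling $r$ until it exceeds $r_0$.

Suppose instead that $r_j\to0$, $\ell_j=W(p_j,r_j)\to0$ and $W(p_j,2r_j)>\ell_j$. Let $u_j=u_{p_j,r_j}$, rotated so that the minimum defining $\ell_j$ is attained at $e=(0,1)$. By Corollary~\ref{cor:qc}, the planar sets $\{\xi:u_j(\xi)\ge-s\}$, $s\ge0$, are star-shaped about $0$. So, on any bounded region and for large $j$,
\begin{equation}\label{eq:thin}
u_j(\xi)\ge-1\quad\Longrightarrow\quad|y|\le\ell_j\max\{1,|\xi|\}.
\end{equation}

\emph{Step I: A long segment.} Let $V$ be the upper limit of the stretched functions $(x,y)\mapsto\min\{u_j(x,\ell_jy,0),0\}$. By \eqref{eq:Q}, the closed set $\{V=0\}$ is convex. It contains $0$, and by \eqref{eq:thin} it lies in $\{|y|\le\max\{1,|x|\}\}$. Lemma~\ref{lem:line} applies to $u_j$. Together with \eqref{eq:thin}, it shows that $\{V=0\}$ contains points with any prescribed value of $x$. So this set has recession directions $(1,\sigma)$ and $(-1,\sigma')$. Their sum is vertical and must vanish. Hence $V=0$ on the line $y=\sigma x$.

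Let $a_j^\pm\in\R^2$ be recovery points for $\pm(200,200\sigma)$, written in the unstretched variables. By \eqref{eq:Q}, $u_j\ge-o(1)$ on $[a_j^-,a_j^+]$.

\emph{Step II: The width persists.} Since $W(p_j,2r_j)>\ell_j$, star-shapedness provides $\xi_j=(x_j,y_j)$ with
\[
|\xi_j|\le2,\qquad u_j(\xi_j)\ge-4,\qquad|y_j-\sigma\ell_jx_j|=2\ell_j .
\]
By \eqref{eq:Q}, $u_j\ge-4-o(1)$ on the triangle with vertices $a_j^\pm$ and $\xi_j$. For large $j$ this triangle contains a rectangle of height $\frac74\ell_j$, whose base lies in $[a_j^-,a_j^+]$, has length $40$, and has its midpoint on the $y$-axis.

After a left translation and a rotation, place the box of Lemma~\ref{lem:box} over this rectangle, with $R=20$ and $\ell=\frac74\ell_j$. On the box $z=O(\ell_j)$, so we may take $t_0=-4-o(1)$ and $t_1=-o(1)$. Since $400/(13\cdot7)>4$, we obtain $u_j\ge-o(1)$ at height $\frac32\ell_j$ above the midpoint of the base. That point tends to $0$ and has $|y|=(\frac32+o(1))\ell_j$. This contradicts \eqref{eq:thin}.
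\end{proof}

\subsection{Large oscillation implies flatness}

\begin{defn}
A solution $u$ is \emph{$\eps$-flat at $p$ at scale $R$} if $u_{p,R}$ is defined on $B_{1/\eps}$ and, after a rotation,
\[
\pm u_{p,R}\ge1/\eps\qquad\text{on }B_{1/\eps}\cap\{\pm y\ge\eps\}.
\]
\end{defn}

\begin{prop}\label{prop:flat}
For every $\eps>0$ there are $N,r_0>0$ with the following property. If $p\in K$, $r\le r_0$ and $\osc_{B_r(p)}u\ge Nr^2$, then $u$ is $\eps$-flat at $p$ at some scale $R\ge r$.
\end{prop}

\begin{proof}
Let $p_j\in K$, $r_j\to0$ and $\omega_j=\osc_{B_{r_j}(p_j)}u$ satisfy $\omega_j/r_j^2\to\infty$. Set $R_j=(r_j^2\omega_j)^{1/4}$ and $u_j=u_{p_j,R_j}$. Then $R_j\to0$, $r_j/R_j\to0$ and $\omega_j/R_j^2\to\infty$. It suffices to show that, up to a subsequence and a rotation, there is $\eta_0>0$ with
\begin{equation}\label{eq:pm}
\pm u_j\to+\infty\qquad\text{locally uniformly in }\{0<\pm y<\eta_0\}.
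\end{equation}
Indeed, for large $j$ this gives $\eps$-flatness at the scale $\eps\eta_0R_j/2\ge r_j$.

\emph{Step I: The positive side.} Let $a_j$ be a maximum point of $u_j$ in $B_{r_j/R_j}$, and set $v_j(q)=u_j(a_j*q)-u_j(a_j)$. Let $V$ be the upper limit of the restrictions of $v_j$ to $\R^2$. By \eqref{eq:Q}, the set $\{V>-\infty\}$ is convex, and the $v_j$ are locally uniformly bounded below in its interior. But $v_j\to-\infty$ along a sequence tending to $0$. So $0$ is a boundary point, and after a rotation $V=-\infty$ on $\{y<0\}$. By Lemma~\ref{lem:line}, $V\ge0$ on the $x$-axis.

Fix $x\in\R$ and let $q_j\in\R^2$ be recovery points for $(x,0)$. Proposition~\ref{prop:nc}, applied to a slightly larger compact set, gives $\xi_j=(x_j,y_j)$ with $|\xi_j|\le1$, $|y_j|\ge c_0$ and $v_j(q_j*\xi_j)\ge-2$ for large $j$. Since $V=-\infty$ on $\{y<0\}$, eventually $y_j\ge c_0$. There are also $\xi_j^\pm\to(\pm2,0)$ with $v_j(q_j*\xi_j^\pm)\ge-1$. Applying \eqref{eq:Q} at $q_j$ in the triangle with vertices $\xi_j^\pm,\xi_j$, we get
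\[
\liminf_j\,\min_{y\in I}v_j[x,y,0]\ge-C\qquad\text{for every compact }I\subset(0,c_0/2],
\]
where $C$ does not depend on $x$. We can thus apply Lemma~\ref{lem:strip}, centred at any point of the $x$-axis and with $R$ arbitrarily large. It gives $v_j[x,\eta,0]\to+\infty$ for all $x$ and all $0<\eta\le\eta_0=c_0/(2k)$. By \eqref{eq:Q} and $|Zv_j|\le M$, the divergence is locally uniform in $\{0<y<\eta_0\}$. The same holds for $u_j$, since $a_j\to0$ and $u_j(a_j)\ge0$.

\emph{Step II: The negative side.} Suppose that, along a subsequence, $u_j(b_j)\ge-C$ with $b_j\to b$ and $y(b)<0$. Let
\[
\Pi=\{y=\eta_0/2\},\qquad S=\{y(b)<y\le\eta_0/2\},\qquad\Sigma=S\cap(b*\R^2).
\]
Corollary~\ref{cor:qc}, applied to the horizontal segments from $b_j$ to $\Pi$, shows that $u_j\ge-C-o(1)$ on compact subsets of $\Sigma$.

A point $b*(\xi,z)\in S$ is horizontally aligned with $b*\xi'\in\Sigma$, where $\xi'$ is determined by $y'=y/2$ and $z+\frac12\xi\wedge\xi'=0$. It therefore lies on a horizontal segment from $\Sigma$ to $\Pi$. So $u_j\ge-C-o(1)$ on compact subsets of $S$.

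Now apply Lemma~\ref{lem:box}, rotated by $\pi$, with the face in $\Pi$ centred at $(0,\eta_0/2,0)$, with $\ell=(\eta_0+|y(b)|)/2$, and with $R$ arbitrarily large. We obtain $u_j(0)\to+\infty$, whereas $u_j(0)=0$. This proves \eqref{eq:pm}.
\end{proof}

\section{Regularity at flat points}\label{s:flat}

The main step of this section is the following $\eps$-regularity statement.

\begin{prop}\label{prop:eps}
There are $\eps_0,c>0$, depending only on $M$, with the following property. If an $M$-solution $u$ with $u(0)=0$ is $\eps_0$-flat at $0$ at scale $1$, then $u$ is smooth near $0$ and $|\nabla u(0)|\ge c$. If moreover $|\nabla u|\le A$ almost everywhere in $B_{1/A}$, then each derivative of $u$ at $0$ is bounded in terms of its order, $A$ and $M$.
\end{prop}

\subsection{The model operators}
Let $1\le a\le2$, and let $\kappa$ range in a compact subset of $(0,\infty)$. We denote by $\cK$ either of the operators
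\[
\partial_x^2-a\partial_t\quad\text{in the variables }(x,t),\qquad
(\partial_x-\kappa t\partial_\omega)^2-a\partial_t\quad\text{in the variables }(x,\omega,t).
\]
The variables $x,t,\omega$ have weights $1,2,3$, and degrees and orders are counted with these weights. Set $Q_r=\{x^2/r^2+\omega^2/r^6\le1,\ |t|\le r^2\}$, omitting $\omega$ in the first case. Both operators are hypoelliptic \cite{Hor}. By scaling, if $\cK f=0$ in $Q_r$, then the derivatives of $f$ of order $n$ are bounded by $C_nr^{-n}\sup_{Q_r}|f|$ in $Q_{r/2}$. These estimates are transported to other points by the symmetries
\[
(x,\omega,t)\mapsto(x+x_0,\ \omega+\omega_0-\kappa t_0x,\ t+t_0).
\]

\begin{lem}\label{lem:camp}
Let $\beta>0$ be a non-integer and let $f$ be bounded. Suppose that for every $r\le r_0$ there is $f_r$ with $\cK f_r=0$ and $|f-f_r|\le Cr^\beta$ in $Q_r$. Then there is a polynomial $P$ of degree less than $\beta$ with $|f-P|\le C'r^\beta$ in $Q_r$ for all $r\le r_0$. Its coefficients and $C'$ are controlled by $C$, $r_0$, $\beta$ and $\sup|f|$.
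\end{lem}

\begin{proof}
The derivatives of order $n$ of $f_r-f_{r/2}$ are $O(r^{\beta-n})$ in $Q_{r/4}$. Sum over dyadic $r$. For $n<\beta$, the derivatives of $f_r$ at $0$ converge at the rate $r^{\beta-n}$, and their limits define $P$. For $n>\beta$, the derivatives of $f_r$ are $O(r^{\beta-n})$ in $Q_{r/4}$. Taylor's formula concludes the proof.
\end{proof}

For a test function $\psi$, let $\|\psi\|$ be one plus the size of its $2$-jet at the contact point.

\begin{lem}\label{lem:approx}
Let $0<\eps\le1$. Let $\bar v,v^+,v^-$ be functions on $Q_1$, with $\pm v^\pm$ upper semicontinuous, such that
\[
|\bar v|\le C_0,\qquad|v^\pm-\bar v|\le C_0\eps,\qquad|\bar v(\bp)-\bar v(\bp')|\le C_0(|\bp-\bp'|+\eps)^{1/2}.
\]
Assume that $\pm\cK\psi\ge-C_0\eps\|\psi\|^5$ whenever $\psi\in C^2$ touches $v^+$ from above, respectively $v^-$ from below, at an interior point. Then there is $f$ with $\cK f=0$ and $|\bar v-f|\le C\eps^{1/200}$ in $Q_{1/2}$.
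\end{lem}

\begin{proof}
We may assume that $\sigma=\eps^{1/100}$ is small. By extension and mollification, choose a smooth $h$ with $|h-\bar v|\le C\sigma^{1/2}$ on $Q_1$ and $\|h\|_{C^2}\le C\sigma^{-2}$. Solve $\cK f=0$ in $\{x^2+\omega^2<1,\ -1<t<2\}$, with $f=h$ on the parabolic boundary. The obvious barriers give
\[
|f-h|\le C\sigma^{-2}\min\{1-x^2-\omega^2,\ 1+t\}.
\]
For the second operator, such an $f$ is obtained by adding $\mu\partial_\omega^2$ and taking a weak limit as $\mu\to0$; it is smooth by hypoellipticity.

Thus $|f-v^\pm|\le C\sigma^{1/2}$ within distance $\sigma^3$ of the parabolic boundary. In the rest of $Q_1$, the interior estimates bound the $2$-jet of $f$ by $C\sigma^{-18}$. For large $C_1$ set
\[
\psi=f+C_1\sigma^{1/2}+\sigma(1+t)+C_1(t-\tfrac12)_+^3 .
\]
A positive maximum of $v^+-\psi$ would lie outside the boundary layer and at $t<1$. There we would have $-\sigma\ge\cK\psi\ge-C\eps\sigma^{-90}=-C\sigma^{10}$, which is false. So $v^+\le\psi$. The lower bound for $v^-$ is symmetric.
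\end{proof}

\subsection{Proof of Proposition~\ref{prop:eps}}
For $|x|,|w|,|t|\le10$, let $\phi(x,w,t)$ be the set of $y\in[-10,10]$ with $u[x,y,w]=t$. By flatness and Corollary~\ref{cor:qc}, it is a nonempty interval in $(-\eps_0,\eps_0)$, with $u<t$ below it and $u>t$ above it. Until we know that it is a single point, inequalities for $\phi$ refer to all its values. The bound on $Zu$ gives
\begin{equation}\label{eq:mon}
\phi(x,w,t)\le\phi(x,w',t')\qquad\text{if }t'>t+M|w-w'|.
\end{equation}
Moreover, $\phi$ is a viscosity solution of
\begin{equation}\label{eq:E}
\mathcal E[\phi]:=D(D\phi)-\big(1+(D\phi)^2\big)\phi_t=0,\qquad D=\partial_x-\phi\,\partial_w .
\end{equation}
Indeed, if $\psi$ touches $\phi$, then $\psi_t>0$ because $u$ is Lipschitz. The function $\Phi$ defined by $\psi(x,w,\Phi)=y$ touches $u$ from the opposite side, and $\nabla^2\Phi(\tau,\tau)=-D(D\psi)/\big((1+(D\psi)^2)\psi_t\big)$.

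A left translation and a shift in time move any point of the graph over $\{|x|,|w|,|t|<1\}$ to the origin. Afterwards $|\phi|\le2\eps_0$ on $E_1$, where $E_r=\{|x|\le r,\ |w|\le r^2,\ |t|\le r^2\}$. Steps I and II apply at any such point, with constants depending only on $M$.

\smallskip
\emph{Step I: Approximation by caloric functions.} Let $\gamma=1/800$. Suppose that $|\phi-bx|\le\ell$ on $E_{4r}\subset E_1$, where $|b|\le1$ and $\eps=\ell/r$ is small. We claim that there is a solution $f$ of $f_{xx}=(1+b^2)f_t$ with
\begin{equation}\label{eq:cal}
|\phi(x,-bx^2/2,t)-bx-f(x,t)|\le C\eps^\gamma\ell\qquad\text{in }Q_{r/2}.
\end{equation}

Write $\phi=bx+\ell\,v\big(\frac xr,\frac{w+bx^2/2}{r\ell},\frac t{r^2}\big)$ and call the new variables $(x,\omega,t)$. Then $|v|\le1$ for $|x|\le4$, $|\omega|\le8/\eps$, $|t|\le16$, and
\begin{equation}\label{eq:v}
D(Dv)=\big(1+(b+\eps Dv)^2\big)v_t,\qquad D=\partial_x-v\,\partial_\omega .
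\end{equation}
Also, \eqref{eq:mon} holds for $v$ with $M\eps$ in place of $M$. Let $\bar v(x,t)$ be any value of $v(x,0,t)$.

Fix $|x'|,|t'|\le2$ and put $t''=t'-9M\eps$. Consider the two horizontal segments that start at the point of height $\bar v(x',t')$ over $(x',0)$ and end at height $1$ over $x=\pm4$. By Corollary~\ref{cor:qc} they lie in the superlevel set of time $t'$, and $|\omega|\le6$ along them. Hence
\[
v(x,\omega,t'')\le\bar v(x',t')+|x-x'|\qquad\text{for }|x|\le3,\ |\omega|\le1 .
\]
For $0<\sigma\le1$, compare $v$ on $\{|x-x'|\le1,\ |\omega|\le1,\ t''\le t\le t''+5\}$ with
\[
\psi=\bar v(x',t')+2\sigma+2\sigma^{-1}\big((x-x')^2+C_1(t-t'')\big)+2\omega^2 .
\]
On the boundary $v\le\psi$. At an interior contact point with a vertical translate of $\psi$, the left side of \eqref{eq:v} is at most $C/\sigma$, because $|v|\le1$. The right side is at least $2C_1/\sigma$. So $v\le\psi$ if $C_1$ is large. Optimizing in $\sigma$ and using monotonicity in $t$, we find
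\[
|\bar v(\bp)-\bar v(\bp')|\le C(|\bp-\bp'|+\eps)^{1/2}\qquad\text{on }\{|x|,|t|\le2\}.
\]

Now set $v^+=\max_\omega(v-\eps^{1/2}\omega^2)$ and $v^-=\min_\omega(v+\eps^{1/2}\omega^2)$. The extrema are attained where $|\omega|\le2\eps^{-1/4}$, so $|v^\pm-\bar v|\le C\eps^{3/8}$ on $Q_1$ by \eqref{eq:mon}. If $\psi(x,t)$ touches $v^\pm$ as in Lemma~\ref{lem:approx}, then $\psi\pm\eps^{1/2}\omega^2$ touches $v$, and its $\omega$-derivatives are $O(\eps^{1/4})$. By \eqref{eq:v}, Lemma~\ref{lem:approx} applies with $\eps^{1/4}$ in place of $\eps$. This proves \eqref{eq:cal}.

\smallskip
\emph{Step II: Expansion of second order.} Choose $\beta_0\in(1,2)$ such that $\beta_1=\beta_0+\gamma(\beta_0-1)$ lies in $(2,3)$. By \eqref{eq:cal}, the interior estimates for $f$, and \eqref{eq:mon}, there is $b'$ with $|b'-b|\le C\eps$ such that
\[
|\phi-b'x|\le C(\lambda^2+\eps^\gamma)\ell\le\lambda^{\beta_0}\ell\qquad\text{on }E_{4\lambda r},
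\]
provided first $\lambda$ and then $\eps$ are small. If $\eps_0$ is small, we can iterate, starting from $b=0$ and $r=1/4$. We obtain $b_0$, with $|b_0|\le1$, such that $|\phi-b_0x|\le Cr^{\beta_0}$ on $E_r$ for all $r\le1$. In particular, $\phi$ is single-valued and continuous.

Apply \eqref{eq:cal} again for all small $r$, with $b=b_0$ and $\ell=Cr^{\beta_0}$. The error is $Cr^{\beta_1}$. Lemma~\ref{lem:camp} and \eqref{eq:mon} give bounded numbers $b_1,\kappa$ with
\begin{equation}\label{eq:exp}
\phi=b_0x+\tfrac12b_1x^2+\kappa t+O\big(r^{\beta_1}+|w+b_0x^2/2|\big)\qquad\text{on }E_r .
\end{equation}
Thus $\phi_t$ exists at every base point, and $\phi_t\le C(M)$. Since $u$ is Lipschitz, there is some $A$ as in the statement. Then $\phi_t\ge1/A$ in an open neighbourhood $\mathcal O$ of the origin whose size depends only on $A$ and $M$. From now on, constants may also depend on $A$.

\smallskip
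\emph{Step III: Expansions of all orders.} For $\bp=(x_0,w_0,t_0)\in\mathcal O$ let
\[
\pi_\bp(x)=\phi(\bp)+b_0(x-x_0)+\tfrac12b_1(x-x_0)^2,
\]
where $b_0,b_1,\kappa$ are given by \eqref{eq:exp} at $\bp$. We use the adapted coordinates $x-x_0$, $t-t_0$ and $\omega=w-w_0+\int_{x_0}^x\pi_\bp$, and write $Q_r(\bp)$ for the corresponding cylinders. In these coordinates $D=\partial_x-(\phi-\pi_\bp)\partial_\omega$. For a non-integer $\beta\ge\beta_1$, consider the following statement.

\smallskip
\noindent$(\mathrm H_\beta)$ \ For each $\bp\in\mathcal O$ there is a polynomial $P_\bp$ with $|\phi-P_\bp|\le Cr^\beta$ in $Q_r(\bp)$ for $r\le r_0$. Its degree and coefficients, as well as $C$ and $r_0$, are controlled locally uniformly in $\bp$.
\smallskip

By \eqref{eq:exp}, $(\mathrm H_{\beta_1})$ holds. We prove that $(\mathrm H_\beta)$ implies $(\mathrm H_{\beta'})$ for all non-integer $\beta'\le\beta+(\beta_1-2)/200$. Fix $\bp$ and take it as the origin of the adapted coordinates. Write $P=P_\bp$, whose part of degree at most two is $\pi_\bp+\kappa t$, and set
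\[
v(x,\omega,t)=r^{-\beta}(\phi-P)(rx,r^3\omega,r^2t).
\]

First, $v$ is uniformly $\frac12$-H\"older on $Q_1$. Let $\bp'\in Q_r(\bp)$. Along the curve where the coordinates $\omega,t$ adapted to $\bp'$ vanish, \eqref{eq:exp} at both points gives $\phi=\pi_{\bp'}+O(r^2)$ and $\phi=\pi_\bp+O(r^2)$ for $|x|\le r$. Hence $|\pi_\bp-\pi_{\bp'}|\le Cr^2$ there. After rescaling, the two systems of adapted coordinates thus differ by a bounded translation and by adding to $\omega$ a bounded cubic polynomial in $x$. In particular $Q_r(\bp)\subset Q_{Cr}(\bp')$. So the rescaled polynomial $r^{-\beta}(P_\bp-P_{\bp'})$ is bounded on $Q_1$, hence uniformly Lipschitz. Points at rescaled distance $s^3\le1$ from $\bp'$ lie in $Q_{Csr}(\bp')$, where $r^{-\beta}|\phi-P_{\bp'}|\le Cs^2$. This gives the H\"older bound.

Next let $\cK=(\partial_x-\kappa t\partial_\omega)^2-(1+b_0^2)\partial_t$, and write $\psi_r=\psi(x/r,\omega/r^3,t/r^2)$ for a test function $\psi$. For the function $P+r^\beta\psi_r$, the operator $rD$ becomes $\partial_x-(\kappa t+O(r)+r^{\beta-2}\psi)\partial_\omega$ in the rescaled variables, where $O(r)$ is meant in $C^1(Q_1)$. Expanding \eqref{eq:E}, we obtain
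\begin{equation}\label{eq:lin}
r^{2-\beta}\big(\mathcal E[P+r^\beta\psi_r]-\mathcal E[P]\big)=\cK\psi+O\big(r^{\min\{1,\beta-2\}}\|\psi\|^5\big).
\end{equation}

The polynomial $\mathcal E[P]$ has no terms of degree less than $\beta-2$. Otherwise, after rescaling, $r^{2-\beta}\mathcal E[P]$ would tend uniformly to $+\infty$ or to $-\infty$ on some ball in $Q_1$. But inside that ball the bounded function $v$ can be touched from both sides by paraboloids of bounded opening, and \eqref{eq:lin} gives a contradiction.

Let $n=\lceil\beta\rceil$. The operator $\cK$ maps the homogeneous polynomials of degree $n$ onto those of degree $n-2$. This is seen by repeated integration in $t$, since $(\partial_x-\kappa t\partial_\omega)^2$ lowers the ordinary degree in $(x,\omega)$. By \eqref{eq:lin} with $n$ in place of $\beta$, we can add a homogeneous term of degree $n$ to $P$ so that $\mathcal E[P]=O(r^{n-1})$ in $Q_r$. This preserves the bounds on $v$, and now $r^{2-\beta}\mathcal E[P]=O(r)$.

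By \eqref{eq:lin}, Lemma~\ref{lem:approx} applies to $\bar v=v^\pm=v$ with $\eps=r^{\beta_1-2}$. Lemma~\ref{lem:camp}, applied to $\phi-P$, then gives $(\mathrm H_{\beta'})$.

\smallskip
\emph{Step IV: Conclusion.} Thus $(\mathrm H_\beta)$ holds for all $\beta$. Since $Q_r(\bp)$ contains a Euclidean ball of radius $cr^3$ about $\bp$, the function $\phi$ has locally uniform polynomial approximations of every order. By Campanato's characterization of H\"older spaces, $\phi\in C^\infty(\mathcal O)$, with bounds. As $1/A\le\phi_t\le C(M)$, the implicit function theorem gives the smoothness of $u$ and the estimates, together with $Yu(0)=1/\phi_t(0)\ge c(M)$.\qed

\subsection{A gradient estimate}
To use Proposition~\ref{prop:eps} at all scales, we need a scale-invariant value of $A$. We obtain it by Bernstein's method, with a cut-off that depends on the tangent line.

\begin{lem}\label{lem:grad}
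If $u$ is a smooth $M$-solution with $\nabla u\ne0$ on $B_{10}$, then $|\nabla u(0)|\le C\exp(C\osc_{B_{10}}u)$, where $C=C(M)$.
\end{lem}

\begin{proof}
Let $F=(g^2+m^2)^{1/2}$ and $\beta=(g\,\tau m-m\,\tau g)/F^2$. By \eqref{eq:Lg},
\[
LF=\frac{gLg}F+F\beta^2\ge F(\beta^2+2\beta),\qquad\tau\log F=\tau\log g+Hm\beta .
\]
Let $L'f=Lf+2(\tau\log g)\tau f=\nabla^2f(\tau,\tau)+Hm\,\tau f$. Then $L'\theta=0$ and $L'u=-1$. For $\chi\ge0$ we get
\begin{equation}\label{eq:bern}
F^{-1}L(F\chi)\ge(\beta^2+2\beta)\chi+L'\chi+2Hm\beta\,\tau\chi .
\end{equation}

Put $s=\langle\xi,\tau\rangle$, $h=\langle\xi,\nu\rangle$ and $\zeta=z-hs/2$. On the set $\{|s|<\pi/2,\ h^2+\zeta^2<1\}$, which is relatively compact in the interior of $B_{10}$, define
\[
\chi_0=(1-h^2-\zeta^2)^2\cos^2s,\qquad\chi=e^{-\lambda u}\chi_0 .
\]
Here $\chi_0$ is a fixed smooth function of the point and of $\theta$. If $\theta$ is frozen, then along the horizontal line with direction $\tau$ we have $s'=1$ and $h'=\zeta'=0$, so $\chi_0''\ge-2\chi_0$. Since $\tau\theta=H$ and $L'\theta=0$, it follows that
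\[
L'\chi_0\ge-2\chi_0-C(H+H^2),\qquad|\tau\chi_0|\le C(1+H).
\]
Recall that $\tau u=0$. Where $H\le\chi_0$, the right side of \eqref{eq:bern} is therefore at least $(\beta^2-C|\beta|+\lambda-C)\chi$. This is positive for $\lambda=\lambda(M)$ large. Hence $g\chi_0<1$ at a maximum point of $F\chi$, and so $F\chi_0\le1+M$ there. Since $\chi_0(0)=1$, the lemma follows.
\end{proof}

\subsection{The Lipschitz bound for the horizontal gradient}

\begin{prop}\label{prop:c11}
The gradient $\nabla u$ exists everywhere and is locally Lipschitz with respect to $d$. Moreover, Theorem~\ref{thm:reg}{\rm(ii)} holds.
\end{prop}

\begin{proof}
Take $N,r_0$ from Proposition~\ref{prop:flat}, for $\eps=\eps_0$ and for a compact neighbourhood of $K$, with $r_0$ small. Let $N'=144N+100M/r_0$. For $p\in K$, let $\rho=\rho(p)$ be the largest $r\in[0,r_0]$ with $\osc_{B_r(p)}u\ge N'r^2$. Since the oscillation is at most $2Mr$, we have $\rho\le r_0/50$.

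Suppose that $\rho>0$. Every $q\in B_{11\rho}(p)$ satisfies $\osc_{B_{12\rho}(q)}u\ge N(12\rho)^2$, so $u$ is $\eps_0$-flat at $q$ at a scale $R(q)\ge\rho$. By Proposition~\ref{prop:eps}, $u$ is smooth near $q$ and $|\nabla u(q)|\ge cR(q)$. The maximality of $\rho$ gives $\osc_{B_{11\rho}(p)}u\le121N'\rho^2$. Lemma~\ref{lem:grad} then yields $|\nabla u|\le C\rho$ in $B_\rho(p)$. Thus $\rho$, $R(p)$ and $|\nabla u(p)|$ are comparable. The second part of Proposition~\ref{prop:eps}, applied to $u_{p,R(p)}$, gives $|\nabla^nu(p)|\le C_n|\nabla u(p)|^{2-n}$.

If $\rho(p)=0$, then $|u-u(p)|\le N'd(p,\cdot)^2$ near $p$, so $\nabla u(p)=0$. If $\rho(q)>0$, such a point $p$ cannot lie in $B_{\rho(q)}(q)$. Therefore $|\nabla u(q)|\le C\rho(q)\le Cd(p,q)$. Together with the bound on the second derivatives off $\cC$, this gives the Lipschitz estimate along geodesics.
\end{proof}

\section{Characteristic points and proof of Theorems~\ref{thm:cyl} and~\ref{thm:reg}}\label{s:char}

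\subsection{Blow-up limits}
Let $\mathcal F$ be the set of limits of sequences $u_{p_j,r_j}$ with $p_j\in K$, $r_j\to0$ and $|\nabla u(p_j)|/r_j\to0$. By Proposition~\ref{prop:c11}, every such sequence has a subsequence that converges locally uniformly, together with the horizontal gradients. The limit $U$ is an $M$-solution on $\bH$ with $U(0)=0$ and $\nabla U(0)=0$, and $\nabla U$ is $d$-Lipschitz with a uniform constant. The convergence is smooth on the set $\{\nabla U\ne0\}$ of \emph{regular points}. This set is dense, since a solution is nowhere locally constant. The family $\mathcal F$ is closed under $U\mapsto U_{0,r}$ and under limits.

\begin{lem}\label{lem:sc}
There are $c,C,r_0>0$ such that
\begin{equation}\label{eq:sc}
u(p*\xi)\le u(p)+C|\nabla u(p)||\xi|-c|\xi|^2\qquad\text{for }p\in K,\ |\xi|\le r_0 .
\end{equation}
Every $U\in\mathcal F$ satisfies such an inequality for all $p$ and $\xi$.
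\end{lem}

\begin{proof}
We first show that $U(e)<0$ for every $U\in\mathcal F$ and every unit vector $e$. Along an integral curve of $g\tau$ we have $\dot\theta=1$ and $|\dot g|\le Cg$. A curve that starts at a regular point near $0$ therefore remains regular and near $0$ while $\theta$ makes a full turn. So there are regular points $q_n\to0$ with $\nu(q_n)=e$. Quasiconcavity gives $U(q_n*se)\le U(q_n)$ for $s>0$. Hence $U\le0$ on $\R^2$.

Suppose that $U(e)=0$, say for $e=(1,0)$. Then $U=0$ on the segment $[0,e]$. This segment has no regular points, because at such a point the second derivative along it would be $-1$. Hence $-Cy^2\le U[x,y,0]$ for $0\le x\le1$. The previous paragraph applies at $e/2$ and gives $U[\frac12,y,0]\le0$. But Lemma~\ref{lem:strip} gives $U[\frac12,\eta,0]\ge c\eta-C\eta^2>0$ for small $\eta$, a contradiction.

If \eqref{eq:sc} fails, there are $p_j\in K$ and $\xi_j\to0$ that violate it with $C=j$ and $c=1/j$. By Proposition~\ref{prop:c11}, $|\nabla u(p_j)|/|\xi_j|\to0$. A limit $U\in\mathcal F$ of $u_{p_j,|\xi_j|}$ then has $U(e)\ge0$ for some unit vector $e$, which is impossible. The last assertion follows from \eqref{eq:sc} on a larger compact set, by scaling.
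\end{proof}

Restrict $u$, or some $U\in\mathcal F$, to a horizontal segment. Every zero of the derivative is a strict local maximum: this follows from the equation at regular points and from \eqref{eq:sc} at the others. Consequently,
\begin{equation}\label{eq:uni}
\text{the derivative has at most one zero, and is negative beyond it.}
\end{equation}
By Fubini's theorem in the coordinates $[x,y,w]$, the set $\cC$ has measure zero.

\subsection{The extremal values of the vertical derivative}
Fix $p_0\in\cC$. Let $m_+$ and $m_-$ be the $\limsup$ and the $\liminf$ of $Zu(q)$ as $q\to p_0$ through regular points. Let $U\in\mathcal F$ be the limit of $u_j=u_{p_0,r_j}$ for some $r_j\to0$. Then $m_-\le ZU\le m_+$ at the regular points of $U$.

The drift of $L$ is unbounded near $\cC$, so the identity $Lm=0$ gives no maximum principle across $\cC$. The next proposition replaces it.

\begin{prop}\label{prop:ext}
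Each of the values $m_+$ and $m_-$ is attained by $ZU$ at a regular point.
\end{prop}

\begin{proof}
By reflection it suffices to treat $m_+$. Suppose that $ZU<m_+$ at all regular points. We choose small parameters $\sigma,\alpha,\eta,\eps$ in this order, then $j$ large, and finally $h>0$ small. The constants $c,C$ depend on none of them. In this proof we write $u$ for $u_j$.

\emph{Step I: Doubling the variables.} Let $\chi=x^2+y^2+z^2$ and $\mathcal B=\{\chi\le1\}$. Define
\[
\begin{array}{llll}
f=1-\eps\alpha\chi/m_+,\quad&\chi_0=0,&\psi(s)=s^{2+\sigma}/(2+\sigma),\quad&\text{if }m_+\ne0,\\[2pt]
f=1,&\chi_0=\eps\alpha\chi,\quad&\psi(s)=(s-1)_+^3/3,&\text{if }m_+=0.
\end{array}
\]
The field $V=fZ+(Yf)X-(Xf)Y$ is a contact field \cite{KR}: the brackets $[V,X]$ and $[V,Y]$ are horizontal. So its flow $\Theta_h$ preserves horizontal curves. Put $v=u\circ\Theta_h$. For $(p,q)\in\mathcal B\times2\mathcal B$, write $p^{-1}*q=(\xi,\zeta)$ and consider
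\[
\Xi_h(p,q)=v(q)-u(p)-\eps h\,\psi\Big(\frac{|\xi|}{\eps h}\Big)-\frac{M\zeta^2}h-h\chi_0(p).
\]
Since $u$ is Lipschitz, $(|\xi|+|\zeta|)/h$ stays bounded at maximum points as $h\to0$.

\emph{Step II: The maximum is interior.} Let $\psi^*(g)=\sup_{s\ge0}(gs-\psi(s))$, so that $0\le\psi^*(g)\le Cg$ for bounded $g$. At regular points set
\[
\mathcal H=Vu+\frac{m^2}{4M}+\eps\psi^*(|\nabla u|)-\chi_0 .
\]
Let $G(m)=m+m^2/(4M)$, which satisfies $G'\ge\frac12$ on $[-M,M]$. Optimizing in $q$ shows that $\liminf_{h\to0}h^{-1}\max\Xi_h\ge\mathcal H(p)$ for every regular $p\in\mathcal B$. Letting $p\to0$ with $m(p)\to m_+$, we get
\begin{equation}\label{eq:low}
\liminf_{h\to0}h^{-1}\max\Xi_h\ge G(m_+).
\end{equation}
Conversely, suppose that maximum points converge to $(\bar p,\bar p)$ along a sequence $h\to0$. Since the characteristic set is null, the increments of $u$ near $\bar p$ are bounded by its differentials at nearby regular points. So, along that sequence, $\limsup h^{-1}\max\Xi_h\le\limsup_{p\to\bar p}\mathcal H(p)$.

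We check that the last quantity is less than $G(m_+)$ if $\bar p\in\partial\mathcal B$. On $2\mathcal B$ we have $m\le m_++o(1)$ as $j\to\infty$. Up to an error $O(\eps|\nabla u|)$, the function $\mathcal H$ equals $G(m)-\eps\alpha\chi m/m_+$ in the first case and $G(m)-\eps\alpha\chi$ in the second. Both expressions increase with $m$. Near $\partial\mathcal B$, where $|\nabla u|\le\eta$, this gives
\[
\mathcal H\le G(m_+)-\tfrac12\eps\alpha+C\eps\eta+o(1)\le G(m_+)-\tfrac14\eps\alpha .
\]
Where $|\nabla u|\ge\eta$, our assumption and smooth convergence give $m\le m_+-c_\eta$ with $c_\eta>0$. There $\mathcal H\le G(m_+)-c_\eta/2+C\eps$. In view of \eqref{eq:low}, maximum points stay away from $\partial\mathcal B$ as $h\to0$.

\emph{Step III: Conditions at the maximum.} At a maximum point $(p,q)$ set $s=|\xi|/(\eps h)$ and $\mu=2M\zeta/h$. Vertical variations give $|\mu|\le M+o(1)$ as $h\to0$.

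If $\psi'(s)=0$, then $s\le1$ and $\psi''(s)=0$. Fixing $q$, we see that $u$ is touched from below at $p$ by a $C^2$ function whose horizontal Hessian is $O(h)$. This is impossible. Hence $\xi\ne0$ and $\kappa=\psi'(s)/|\xi|>0$.

Under the variation $(p*ta,q*tb)$, the pair $(\xi,\zeta)$ becomes
\[
\Big(\xi+t(b-a),\ \zeta+\frac t2\,\xi\wedge(a+b)-\frac{t^2}2\,a\wedge b\Big).
\]
Therefore
\begin{equation}\label{eq:first}
\nabla v(q)=\kappa\xi+\frac\mu2J\xi,\qquad\nabla u(p)=\kappa\xi-\frac\mu2J\xi-h\nabla\chi_0(p).
\end{equation}
In particular $\psi'(s)\le C$. Thus $|\xi|\le C\eps h$ and $\eps h\le C/(1+\kappa)$.

Let $S$ be the Hessian of $\xi\mapsto\eps h\psi(|\xi|/(\eps h))$. If $p$ and $\Theta_hq$ are regular and $|a|,|b|\le1$, the second-order condition gives
\begin{equation}\label{eq:second}
\nabla^2v(q)(b,b)-\nabla^2u(p)(a,a)\le S(b-a,b-a)-\mu\,a\wedge b+\frac{C(\alpha+\eps)}{1+\kappa}.
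\end{equation}
We shall take $|a|=1$ and $|b|=\beta=\kappa/(1+\kappa)$. This choice yields the gain
\begin{equation}\label{eq:gain}
1-\beta^2-\kappa(1-\beta)^2=\frac1{1+\kappa}.
\end{equation}
Set $\hat\xi=\xi/|\xi|$.

\emph{Step IV: The case $m_+\ne0$.} Here $\chi_0=0$, so both points are regular by \eqref{eq:first}. Define $\vartheta\in(-\frac\pi2,\frac\pi2)$ by $\mu=2\kappa\tan\vartheta$, and take
\[
a=\cos\vartheta\,J\hat\xi+\sin\vartheta\,\hat\xi,\qquad b=\beta\big(\cos\vartheta\,J\hat\xi-\sin\vartheta\,\hat\xi\big).
\]
These vectors are orthogonal to $\nabla u(p)$ and $\nabla v(q)$, respectively. So $\nabla^2u(a,a)=-1$. The map $\Theta_h$ differs from a vertical translation by $O(\eps\alpha h)$ in $C^2$. It sends the line $q*tb$ to a horizontal curve that is tangent to a level set of $u$, with speed $\beta+O(\eps\alpha h)$ and planar acceleration $O(\eps\alpha h)$. Hence $\nabla^2v(b,b)\ge-\beta^2-C\eps\alpha h$.

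We have $S=\kappa(I+\sigma\hat\xi\otimes\hat\xi)$, and
\[
\kappa|b-a|^2=\kappa(1-\beta)^2+4\kappa\beta\sin^2\vartheta,\qquad\mu\,a\wedge b=4\kappa\beta\sin^2\vartheta .
\]
Moreover,
\[
\kappa\langle b-a,\hat\xi\rangle^2\le4\kappa\sin^2\vartheta=\frac{4\kappa\mu^2}{4\kappa^2+\mu^2}\le\frac C{1+\kappa}.
\]
Now \eqref{eq:second} and \eqref{eq:gain} give $1\le C(\sigma+\alpha+\eps)$, a contradiction.

\emph{Step V: The case $m_+=0$.} Here $s>1$, that is, $|\xi|>\eps h$. We have $v(q)=u(p*(\xi,\zeta+h))$ with $|\zeta|\le h$, and $Zu\le\eps$ for large $j$. So $v(q)-u(p)\le C\eps h$. By \eqref{eq:low}, $\Xi_h(p,q)\ge-\eps h$, and it follows that $\mu^2\le C\eps$. By \eqref{eq:first}, both gradients differ from $\kappa\xi$ by at most $C(\alpha+\sqrt\eps)|\xi|$.

The inequality $\Xi_h(p*\xi,q)\le\Xi_h(p,q)$ gives $u(p*\xi)\ge u(p)-C\alpha|\xi|^2$. By \eqref{eq:sc}, $|\nabla u(p)|\ge c|\xi|$, and hence $\kappa\ge c/2$. So both points are regular, and their tangent directions differ from $\pm J\hat\xi$ by at most $C(\alpha+\sqrt\eps)/(1+\kappa)$.

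Take $a=J\hat\xi$ and $b=\beta a$. Since $\nabla^2u$ is bounded, the left side of \eqref{eq:second} is at least $1-\beta^2-C(\alpha+\sqrt\eps)/(1+\kappa)$. On the right, $S(b-a,b-a)=\kappa(1-\beta)^2$ and $a\wedge b=0$. By \eqref{eq:gain} we get $1\le C(\alpha+\sqrt\eps)$, again a contradiction.
\end{proof}

\subsection{Continuity of the vertical derivative}
We use the following strong maximum principle \cite{Bony,SV,Am}. Let $X_0,X_1$ be smooth vector fields on an open set, and let $f\in C^2$ satisfy $X_1^2f+X_0f\ge0$. Then the set where $f$ attains its maximum is invariant under the flow of $X_1$ and under the forward flow of $X_0$.

\begin{prop}\label{prop:c1}
We have $m_+=m_-$. Consequently $u\in C^1(\Omega)$.
\end{prop}

\begin{proof}
Let $S_\pm$ be the set of regular points where $ZU=m_\pm$. These sets are closed in the regular set, and by Proposition~\ref{prop:ext} we can choose $p_\pm\in S_\pm$. We show that they intersect.

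Call a horizontal segment \emph{descending} if the derivative of $U$ along it is everywhere negative. Its velocity is a positive multiple of $H\nu+B\tau$ plus a multiple of $\tau$. It is therefore a limit of concatenations of integral curves of $\pm\tau$ and of $H\nu+B\tau$. By \eqref{eq:L}, \eqref{eq:Lg} and the strong maximum principle, a descending segment that starts in $S_\pm$ remains in $S_\pm$.

Choose a unit vector $e$ with $\langle\nabla U(p_+),e\rangle\le0$ and $\langle\nabla U(p_-),e\rangle\le0$. By \eqref{eq:uni}, the points $p_\pm*Re$ are regular for all $R>0$. If $\langle\nabla U(p_\pm),e'\rangle<0$, the ray from $p_\pm$ with direction $e'$ is descending, again by \eqref{eq:uni}. Letting $e'\to e$, we find $p_\pm*Re\in S_\pm$.

Take $R_n\to\infty$ such that $U_n=U_{0,R_n}$ converges to some $U_\infty\in\mathcal F$. By \eqref{eq:uni}, $\langle\nabla U_\infty(e),e\rangle<0$. So there are $\sigma>0$ and a neighbourhood $\mathcal N$ of the point $e$ such that $\langle\nabla U_n,a\rangle<0$ on $\mathcal N$, whenever $|a-e|<\sigma$ and $n$ is large. For a small fixed $s>0$, the set
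\[
O=\{sa*sa':|a-e|<\sigma,\ |a'-e|<\sigma\}
\]
has nonempty interior, since $(a,a')\mapsto sa*sa'$ is a submersion at $(e,e)$. The points $q_n^\pm=\delta_{1/R_n}(p_\pm*R_ne)$ both tend to $e$. Hence $q_n^+*O$ meets $q_n^-*O$ for large $n$. A common point is reached from each of $q_n^\pm$ by two segments that are descending for $U_n$. Dilating back, we obtain a point of $S_+\cap S_-$.

Thus $Zu$ extends continuously across the null set $\cC$. Since $u$ is Lipschitz and $\nabla u$ is continuous, $u\in C^1$.
\end{proof}

\subsection{Cylindrical singularities}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
We have shown that $u\in C^1$. Let $du(p)=0$, and let $U$ be a limit of $u_{p,r_j}$ with $r_j\to0$. Since $Zu$ is continuous and vanishes at $p$, the function $U$ depends only on $\xi$. By Proposition~\ref{prop:c11} and Lemma~\ref{lem:sc},
\[
-C|\xi|^2\le U(\xi)\le-c|\xi|^2 .
\]
By Corollary~\ref{cor:qc}, $U$ is quasiconcave on $\R^2$. By \eqref{eq:uni}, it is smooth with nonzero gradient for $\xi\ne0$. The curves $\{U=t\}$, $t<0$, are therefore closed, embedded and convex. They form an ancient solution of the curve shortening flow that shrinks to the origin.

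By \cite[Theorem~1.1]{DHS}, such a solution is a shrinking circle or an Angenent oval. An oval stays in a strip, while our curves sweep out the plane. So $U=-|\xi|^2/2$. As the limit does not depend on the sequence, $u_{p,r}\to U$ as $r\to0$, smoothly where $\nabla U\ne0$. The last assertion follows because $\delta_{1/r}(p^{-1}*\Gamma_{T-r^2})=\{u_{p,r}=-1\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Items (i) and (ii) follow from Proposition~\ref{prop:c11} and \eqref{eq:uni}. The implicit function theorem shows that $\Gamma_t$ is a $C^1$ surface where $du\ne0$. Let $p\in\Gamma_t\cap\cC$ with $Zu(p)\ne0$. By (i), $|\nabla u(q)|\le Cd(p,q)$ near $p$. It remains to prove that $|\nabla u(q)|\ge c\,d(p,q)$ for $q\in\Gamma_t$ near $p$.

Otherwise, rescaling by $d(p,q)$ along a suitable sequence gives a blow-up $U$ at $p$ and a point $(\xi,z)\ne0$ where $U=0$ and $\nabla U=0$. Since $ZU\equiv Zu(p)$, the gradient $\nabla U$ does not depend on $z$. Then \eqref{eq:uni} forces $\xi=0$. But in that case $U(0,z)=Zu(p)\,z\ne0$, a contradiction.
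\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
Note that $T>0$, since a solution has no interior minimum. If $\lambda$ exists, then $u(0)=T$ by continuity, so $0$ is a singular point in $\Omega$. By Theorem~\ref{thm:cyl}, the dilates of $\partial\Omega$ by the factors $\lambda(t)/\sqrt{T-t}$ converge to a cylinder. The cylinder is unbounded, so these factors tend to infinity. Since $0\notin\partial\Omega$, the dilates then leave every compact set, a contradiction.
\end{proof}

\section{Lipschitz solutions and proof of Theorem~\ref{thm:lip}}\label{s:lip}

The solutions of \cite{BFF} are locally uniform limits of smooth solutions of
\begin{equation}\label{eq:regz}
\sum_{i,j=1}^3a_{ij}(P)X_iX_ju=-1\ \text{ in }D,\qquad u=0\ \text{ on }\partial D,\qquad a(P)=I-\frac{P\otimes P}{|P|^2+\delta^2}.
\end{equation}
Here $(X_1,X_2,X_3)=(X,Y,\eps Z)$, $P=\nabla_\eps u=(X_iu)_i$, and $D$ is a smooth approximation of $\Omega$. The limit $\delta\to0$ is taken first. The linearization $\mathcal L$ of \eqref{eq:regz} is elliptic and has no zero-order term. It annihilates $\tilde Xu$, $\tilde Yu$ and $m=Zu$.

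\begin{proof}[Proof of Theorem~\ref{thm:lip}]
\emph{Case} (B). The proof of \cite[Proposition~4.6]{BFF} bounds the Euclidean normal derivative of $u$ on $\partial D$, uniformly in all parameters. By the maximum principle, $\tilde Xu$, $\tilde Yu$ and $Zu$ are uniformly bounded in $D$. So the limit is Lipschitz.

\smallskip
\emph{Case} (C). Take $D=\Omega$ and $\delta=\eps$. Let $\varrho$ be a smooth defining function, positive in $\Omega$. Horizontal lines are Euclidean lines, so (C) says that $\nabla^2\varrho$ is negative on nonzero horizontal tangent vectors. In particular it is negative definite at characteristic points. For $\lambda\ge1$ we have
\[
\sum a_{ij}(\lambda\nabla_\eps\varrho)X_iX_j\varrho=\tr\big((I-\eta\otimes\eta)\nabla^2\varrho\big)+O(\eps),
\]
where $|\eta|\le1$, and $\eta\to\nabla\varrho/|\nabla\varrho|$ locally uniformly on $\{\nabla\varrho\ne0\}$ as $\eps\to0$. By compactness, this expression is at most $-c$ in a fixed neighbourhood of $\partial\Omega$, for small $\eps$. Also, $C-|\xi|^2$ is a strict supersolution of \eqref{eq:regz}.

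Comparison gives first $0\le u\le C$, and then $u\le\lambda\varrho$ near $\partial\Omega$ for a fixed large $\lambda$. As in case (B), the full gradient of $u$ is bounded independently of $\eps$. The same bounds hold for right-hand sides in $[-1,0]$, so \eqref{eq:regz} is solvable by the Leray--Schauder method \cite[Theorem~13.8]{GT}. A subsequential limit as $\eps\to0$ is Lipschitz and vanishes on $\partial\Omega$. It is a viscosity solution by the usual stability argument, since the horizontal block of $a$ has the form $I-\eta\otimes\eta$.

\smallskip
\emph{Case} (A). Here the solutions of \eqref{eq:regz} are axisymmetric. We use two facts from the proofs of \cite[Theorem~4.3 and Proposition~4.5]{BFF}. For fixed $\eps$ and $D$, the solutions are bounded in $C^1(\overline D)$ as $\delta\to0$. Moreover, $\limsup_{\delta\to0}\sup_K|P|\le C_0$ for every compact $K\subset D$, with $C_0$ independent of $K$, $\eps$ and $D$.

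Fix $t_0>0$. The sets $\{u\ge t_0\}$ stay in a compact subset of $D$ as $\delta\to0$. On them, consider
\[
F=|P|^2+\sigma m^2,\qquad\sigma=\tfrac18(u-t_0).
\]
We claim that, for small $\delta$, we have $\sigma m^2\le|P|^2$ at a maximum point of $F$. Suppose not. Then the point is interior and $m\ne0$ there.

Identify $\R^2$ with $\mathbb C$, view $u$ as a function of $\rho=|\xi|^2/4$ and $z$, and put $\alpha=u_\rho+im$. Then $\nabla u=\alpha\xi/2$, and $\tilde\nabla u=(\tilde Xu,\tilde Yu)$ equals $\bar\alpha\xi/2$. In particular $F=|\tilde\nabla u|^2+(\eps^2+\sigma)m^2$. Let $\tau$ be a horizontal unit vector orthogonal to $\nabla u$, so that $a\ge\tau\otimes\tau$. With $E=a(\nabla_\eps m,\nabla_\eps m)$, we get
\[
0\ge\mathcal LF\ge2|\tau\tilde\nabla u|^2+2\sigma(\tau m)^2+2\eps^2E+\tfrac18m^2\mathcal Lu+\tfrac12m\,a(P,\nabla_\eps m).
\]
A direct computation gives
\[
\mathcal Lu=-1-\frac{a(P,\nabla_\eps|P|^2)}{|P|^2+\delta^2}.
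\]
At the maximum point, $\nabla_\eps|P|^2=-\frac18m^2P-2\sigma m\nabla_\eps m$. We also have $m^2\le\eps^{-2}|P|^2$, and $|a(P,\nabla_\eps m)|\le\delta E^{1/2}$ because $a(P,P)\le\delta^2$. Absorbing the mixed terms into $2\eps^2E$, we arrive at
\begin{equation}\label{eq:axi}
2|\tau\tilde\nabla u|^2+2\sigma(\tau m)^2\le\big(\tfrac18+C_\eps\delta^2\big)m^2 .
\end{equation}

Off the axis take $\tau=i\alpha\xi/|\alpha\xi|$. Then $\tau\tilde\nabla u=\frac\xi{2|\xi|}\big(i|\alpha|+|\xi|\,\tau\bar\alpha\big)$, where $\tau\bar\alpha$ denotes the derivative along $\tau$. Hence
\[
|\tau\tilde\nabla u|\ge\tfrac12\big||\alpha|-|\xi|\,\tau m\big| .
\]
On the axis this holds with equality for every $\tau$. Minimizing over the value of $\tau m$, we see that the left side of \eqref{eq:axi} is at least $2\sigma|\alpha|^2/(4\sigma+|\xi|^2)$. Our assumption gives $\sigma m^2>|P|^2\ge|\xi|^2m^2/4$, so this is at least $m^2/4$. For small $\delta$ this contradicts \eqref{eq:axi}, and the claim is proved.

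Therefore $(u-t_0)m^2\le16\sup_{\{u\ge t_0\}}|P|^2$. Passing to the limit, and then letting $t_0\to0$, the solution of \eqref{MCF} satisfies
\[
|\nabla u|\le C_0,\qquad|Zu|\le4C_0\,u^{-1/2}\qquad\text{almost everywhere in }\{u>0\}.
\]
Since $u\ge0$ has no interior minimum, $u>0$ in $\Omega$. Hence $u$ is locally Lipschitz.

In all three cases, Theorem~\ref{thm:cyl} applies at the maximum points of $u$.
\end{proof}

\end{document}
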